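# Power-law time scales in the aging of the spherical p-spin glass at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the pure spherical $p$-spin model, $p\ge3$, after a quench to any temperature $0<T\le T_c$, where $T_c$ is the dynamical transition. We work from the exact two-time equations and make no Ansatz. We prove three results. (i) The total time spent farther than $\eta$ from the threshold energy, or from the marginal plateau, is at most a power of $1/\eta$. (ii) The memory of time $t_w$ is lost after a time at most polynomial in $t_w$. (iii) There is no superaging: the effective age cannot grow faster than the age itself. The last result settles one half of the selection problem for the age function $h(t)$. The other half, subaging, remains open.

**Table of Contents**

1. Introduction
2. Entropy production and quiet windows
3. The geometry of the two-time equations
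4. The plateau in a quiet window
5. From quiet windows to aging
6. Conclusion. What is left of the selection problem?

## 1. Introduction

A glass relaxes more slowly as it gets older. Mean-field theory describes this by a correlation function with two parts,

$$C(t,t_w)\simeq C_{\rm st}(t-t_w)+C_{\rm ag}\big(h(t_w)/h(t)\big). \tag{1}$$

The first part decays to a plateau $q$, and the second decays from $q$ to zero. This solution, due to Cugliandolo and Kurchan [2], is central to the review of Bouchaud, Cugliandolo, Kurchan and Mézard [1].

The solution rests on the assumption that the distant past is forgotten, and it contains no time scale. Any increasing $h$ is allowed. The effective age $\mathcal T_w=h(t_w)/h'(t_w)$ could therefore be much smaller than $t_w$ (subaging), comparable to it (full aging), or much larger (superaging, as for $h=\log t$). Ref. [1] singles out the choice of $h$ as a major open problem. Here we derive time scales directly from the equations of motion.

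### 1.1 The model and its equations

The spins $\phi$ lie on the sphere $|\phi|^2=N$. The energy $H$ is a centered Gaussian field with covariance $N(\phi\cdot\phi'/N)^p/p$. We write $n=p-1\ge2$ and $\beta=1/T$. The Langevin dynamics has generator $\mathcal L=T\Delta-\nabla H\cdot\nabla$ on the sphere, is driven by an $N$-dimensional Brownian motion $B$, and starts from the uniform measure.

We use the following known result [4–7]; the passage from the soft to the hard sphere is in Lemma 3.1 and Section 4.2 of [7]. As $N\to\infty$, the quantities $\phi_t\cdot\phi_s/N$, $\phi_t\cdot B_s/N$ and $H(\phi_t)/N$ converge in probability to $C(t,s)$, $\sqrt{2T}\int_0^sR(t,u)\,du$ and $E(t)$. These limits form the unique solution of the equations of [2,3]:

$$\partial_tR(t,s)=-\mu(t)R(t,s)+n\int_s^tC(t,u)^{n-1}R(t,u)R(u,s)\,du, \tag{2}$$

$$\partial_tC(t,s)=-\mu(t)C(t,s)+n\int_0^tC(t,u)^{n-1}R(t,u)C(u,s)\,du+\int_0^sC(t,u)^nR(s,u)\,du+2TR(s,t), \tag{3}$$

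$$\mu(t)=T-pE(t),\qquad E(t)=-\int_0^tC(t,u)^nR(t,u)\,du. \tag{4}$$

Here $C$ is symmetric, $C(t,t)=R(t,t)=1$, and $R(t,s)=0$ for $t<s$. Moreover $R\ge0$ and $0\le C\le1$ [5]. Equation (3) is usually stated for $t>s$. Its form for $t<s$ follows from (9) below.

The dynamical temperature is given by $T_c^2=(n-1)^{n-1}/n^n$. For $T\le T_c$, let $q$ be the largest root in $(0,1)$ of the marginality condition $nq^{n-1}(1-q)^2=T^2$. The threshold energy is

$$E_{\rm th}=-\frac\beta p\left[1-q^p+(p-2)q^{p-1}(1-q)\right].$$

We measure the integrated response by $b(t,s)=T\int_s^tR(t,u)\,du$. The fluctuation-dissipation theorem (FDT) then reads $b=1-C$.

Finally, let $\rho_t$ be the law of $\phi_t$ given $H$, and $\pi$ the Gibbs measure. The excess free energy per spin is

$$F_N(t)=\frac TN\,\mathbb E\,\mathrm{KL}(\rho_t\Vert\pi).$$

### 1.2 What is known

Aging has been proved for $p=2$ [8], and convergence to equilibrium at sufficiently high temperature [5]. For $p\ge3$, Ref. [9] gives non-sharp bounds on the energy. The closest published result is due to Sellke [7], who showed that the energy reaches the threshold in the further limit $T\to0$. His result does not identify the energy at a fixed temperature, and it does not address the two-time functions.

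On the physics side, Kim and Latz [10] found numerical signs of subaging. Andreanov and Lefèvre [11] obtained a stretched-exponential $h$ by *assuming* that the plateau has a power-law length. We do not know of a derivation that shows the time scales to be power laws at $T>0$.

### 1.3 Results

**Theorem.** *Let $p\ge3$ and $0<T\le T_c$. There are constants $K,r,\epsilon>0$, depending only on $p$ and $T$, such that the following hold for every $\eta\in(0,1)$.*

**(i) Threshold and plateau.** *Outside a bounded set of times $t$ of Lebesgue measure at most $K\eta^{-r}$, one has $|E(t)-E_{\rm th}|\le\eta$ and, for all $0\le\tau\le1/\eta$,*

$$-\eta\le C(t+\tau,t)-q\le\eta+(1+\tau)^{-1/r},\qquad |1-C(t+\tau,t)-b(t+\tau,t)|\le\eta .$$

**(ii) Loss of memory.** *For each $s\ge0$, outside a bounded set of times $t\ge s$ of measure at most $K[(1+s)/\eta]^r$,*

$$C(t,s)\le\eta,\qquad \int_0^sR(t,u)\,du\le\eta .$$

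**(iii) No superaging.** *For every large $s$ there are $t_w\in[s,s^r]$ and $t\in[t_w,4t_w]$ such that $C(t,t_w)\le(1-\epsilon)q$.*

**(iv) No fast relaxation.** *For every large $t$, $\ \liminf_N\,[F_N(t)-F_N(t^r)]\ge t^{-r}$.*

The exceptional sets are bounded. Hence $E(t)\to E_{\rm th}$, and weak ergodicity breaking and weak long-term memory both hold. The content of the theorem is in the rates, which have three consequences.

• *The energy relaxes at least as fast as a power law.* By (i),

$$\frac1t\int_0^t|E(u)-E_{\rm th}|\,du=O\big(t^{-1/(r+1)}\big).$$

• *The relaxation time lies between two powers of the age.* Fix a level in $(0,q)$, and let $\tau_{\rm rel}(t_w)$ be the first lag at which $C(t_w+\tau,t_w)$ reaches it. By (ii), $\tau_{\rm rel}(t_w)=O(t_w^r)$ for all waiting times. By (i), $\tau_{\rm rel}(t_w)\ge t^{1/(2r)}$ for all but a fraction $O(t^{-1/2})$ of the $t_w\in[0,t]$.

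• *The choice of $h$ is restricted.* Suppose (1) holds up to a uniform $o(1)$, with $C_{\rm st}\ge0$ and $C_{\rm ag}$ continuous at $C_{\rm ag}(1)=q$. Then (iii) gives $\limsup h(4t)/h(t)>1$, and hence

$$\liminf_{t_w\to\infty}\mathcal T_w/t_w<\infty .$$

This excludes $h=\log t$, $h=\exp(\log^\nu t)$ with $\nu<1$, and every other superaging law.

The proof has three ingredients.

1. Finite entropy production gives long windows in which FDT nearly holds. This idea is due to Cugliandolo, Dean and Kurchan [12].
2. A comparison principle locates the plateau in such a window with polynomial accuracy. Monotonicity arguments for the *stationary* mode-coupling equation go back to Götze and Sjögren [13].
3. An inequality bounds the energy of the slow part of the configuration. Its constant is the algorithmic threshold of Subag [14] and Huang and Sellke [15], and Sellke [7] first applied that threshold to this dynamics. We derive the inequality from (2)–(4), with a remainder term that controls memory.

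Below, $K$ and $c$ denote positive constants depending only on $p$ and $T$. They may change from line to line. We use the standard fact that $\max|H|/N$ and $\max|\nabla H|^2/N$ have moments bounded uniformly in $N$. In particular $T\le\mu\le K$.

Equation (2) then gives

$$e^{-K(t-s)}\le R(t,s)\le e^{2\sqrt n\,(t-s)} . \tag{5}$$

For the upper bound, compare $R$ with the solution of $\bar R'=n\bar R*\bar R$, $\bar R(0)=1$. This solution is $\sum_j\frac1{j+1}\binom{2j}{j}\,n^j\tau^{2j}/(2j)!$.

## 2. Entropy production and quiet windows

Only a finite amount of free energy can be dissipated. This limits both the violation of FDT and the variation of the energy.

**Lemma 1.** *Let $\nu$ be any vague limit point of the measures $-dF_N$. Its total mass is at most $K$, and for $s\le t$,*

$$|1-C(t,s)-b(t,s)|\le\sqrt{(t-s)\,\nu[s,t]},\qquad|\mu(t)-\mu(s)|\le K\sqrt{(t-s)\,\nu[s,t]} . \tag{6}$$

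*Moreover, for every $s$,*

$$\int_{s+1}^\infty\big(\partial_tC(t,s)\big)^2dt\le K . \tag{7}$$

*Proof.* Put $v_t=-T\nabla\log(d\rho_t/d\pi)$. Then $-\dot F_N=\sigma_N:=\mathbb E|v_t|^2/N$. Also $0\le F_N\le F_N(0)\le2\,\mathbb E\max|H|/N\le K$. Integration by parts against $\pi$ gives, for smooth $g$ and $G$,

$$\int G\,\mathcal Lg\,d\rho_t=\int G\,v_t\cdot\nabla g\,d\rho_t-T\int\nabla G\cdot\nabla g\,d\rho_t . \tag{8}$$

Taking $G=1$ and $g=H$ yields $|\frac d{dt}\mathbb EH(\phi_t)/N|\le K\sqrt{\sigma_N(t)}$.

Next fix $t$, and let $G_i(s,\cdot)$ be the conditional mean of $\phi_t^i$ given $H$ and $\phi_s$. Define

$$C_N=\frac1N\,\mathbb E\,\phi_t\cdot\phi_s,\qquad R_N=\frac1N\sum_i\mathbb E\,[\nabla G_i\cdot\nabla\phi^i](\phi_s).$$

Itô's formula for the martingale $G_i(s,\phi_s)$ shows that $\mathbb E\,\phi_t\cdot B_s/N=\sqrt{2T}\int_0^sR_N$. Combined with (8), it also gives

$$\partial_sC_N=\frac1N\sum_i\mathbb E\left[G_i\,\mathcal L\phi^i+2T\nabla G_i\cdot\nabla\phi^i\right]=TR_N+\frac1N\,\mathbb E[G\cdot v_s].$$

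Since $|G|^2\le N$, the last term is at most $\sqrt{\sigma_N(s)}$ in absolute value. Integrate in time, apply Cauchy–Schwarz and let $N\to\infty$. This proves (6).

For (7), apply (8) to the law of $\phi_t$ conditioned on $\phi_s$, with $G=1$ and $g(\phi)=\phi_s\cdot\phi$. It shows that $(\partial_tC_N)^2$ is at most the mean entropy production of that law. It therefore suffices to bound the relative entropy of that law at time $s+1$ by $KN$ in expectation.

By Girsanov's theorem, its entropy relative to free diffusion is at most $\max|\nabla H|^2/4T$. The free heat kernel at time one, relative to the uniform measure, is bounded by its trace:

$$\sum_k\binom{N+k-1}{k}e^{-Tk/2}=(1-e^{-T/2})^{-N}.$$

Passing from the uniform measure to $\pi$ costs at most $2\beta\max|H|$. Thus (7) holds for $C_N$, and it holds for $C$ by lower semicontinuity. ∎

Call a window $I=[t_0,t_0+L]$ **quiet** if $\nu(I)\le L^{-3}$. In a quiet window the two errors in (6) are at most $1/L$ and $K/L$.

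Since $\int\nu[t,t+L]\,dt\le KL$, *the starting times of non-quiet windows of length $L$ have measure at most $KL^4$*. They form a bounded set, because $\nu$ is finite.

## 3. The geometry of the two-time equations

### 3.1 The trajectory in a space of trees

Equation (3) integrates to

$$C(t,s)=R(t,0)R(s,0)+2T\int R(t,u)R(s,u)\,du+\iint R(t,u)R(s,v)\,C(u,v)^n\,du\,dv . \tag{9}$$

Indeed, regard (3) as a linear equation with given kernels and sources. By (2), the right side of (9) solves it, and so does $C$. By (4), the two also obey the same linear equation along the diagonal. Gronwall's lemma shows that they agree.

Iterating (9) produces tree diagrams. We regard them as orthogonal vectors, in the spirit of the tree basis of Jones and Pesenti [16]. Set

$$\mathcal H_0=\mathbb R\oplus L^2(\mathbb R_+),\qquad\mathcal H_{k+1}=\mathcal H_0\oplus\mathcal H_k^{\otimes n}.$$

These spaces are nested. Let $\mathcal H=\mathcal H_0\oplus\mathcal H^{\otimes n}$ be the completion of their union. Let $P_k$ be the projection on $\mathcal H_k$, the trees of *depth* at most $k$, and put $P_{-1}=0$. The map $\Phi(m)=(0,m^{\otimes n})$ satisfies

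$$\langle\Phi(m),\Phi(m')\rangle=\langle m,m'\rangle^n,\qquad P_{k+1}\Phi(m)=\Phi(P_km).$$

Let $\omega(t)=(R(t,0),\sqrt{2T}R(t,\cdot))\in\mathcal H_0$. Starting from $x^{(-1)}=0$, define

$$x^{(k)}(t)=\omega(t)+\int_0^tR(t,u)\,\Phi\big(x^{(k-1)}(u)\big)\,du .$$

By induction $P_{k-1}x^{(k)}=x^{(k-1)}$. The Gram kernels $C_k$ of $x^{(k)}$ are the iterates of (9), so $0\le C_{k-1}\le C_k\le C$.

Using (5) and $C^n-C_{k-1}^n\le n(C-C_{k-1})$, another induction gives

$$(C-C_k)(t,s)\le a_k(t)a_k(s),\qquad a_k(t)=e^{2\sqrt n\,t}\,\frac{(\sqrt n\,t)^{k+1}}{(k+1)!}.$$

Hence $x^{(k)}$ converges to a curve $x(t)$, with $P_kx=x^{(k)}$ and

$$\langle x(t),x(s)\rangle=C(t,s),\qquad\langle x(t),\Phi(m)\rangle=\int_0^tR(t,u)\langle x(u),m\rangle^n\,du. \tag{10}$$

The depth of $x(t)$ grows at most linearly. Since $a_k(t)\le e^{6\sqrt n\,t}\,4^{-k-1}$,

$$|x(t)-P_kx(t)|\le2^{-k}\qquad\text{for }k\ge9\sqrt n\,t. \tag{11}$$

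### 3.2 States near the threshold are deep

Let $m$ be the average of $x(t)$ over a time interval, so that $|m|\le1$ and $P_0m\ne0$. Define

$$\mathcal E(m)=\langle m,\Phi(m)\rangle,\qquad w(y)=\sqrt{ny^{n-1}},\qquad W(y)=\int_0^yw=\frac{2\sqrt n}{p}\,y^{p/2}.$$

By (4) and (10), $\mathcal E(x(t))=-E(t)$. We call $\delta(m)=W(|m|^2)-\mathcal E(m)$ the **deficit** of $m$. Put

$$\Delta_k=P_k-P_{k-1},\quad q_k=|P_km|^2,\quad w_k=w(q_k),\quad z_k=w_k\Delta_{k+1}m-\Delta_{k+1}\Phi(m).$$

**Lemma 2.** *The deficit is nonnegative. Moreover $\sum_{k\ge0}|z_k|^2\le K\delta(m)$, and $q_{k+1}-q_k\le K\delta(m)^{1/p}$ for all $k\ge-1$. In particular*

$$|P_km|^2\le K(k+1)\,\delta(m)^{1/p}. \tag{12}$$

*Proof.* We have $P_0\Phi(m)=0$ and $|\Delta_{k+1}\Phi(m)|^2=q_k^n-q_{k-1}^n$. Expanding $|z_k|^2$ gives

$$2\mathcal E(m)=\sum_{k\ge0}\left[w_k(q_{k+1}-q_k)+\frac{q_k^n-q_{k-1}^n}{w_k}-\frac{|z_k|^2}{w_k}\right].$$

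The middle term equals $w_k^{-1}\int_{q_{k-1}}^{q_k}w^2$, which is at most $\int_{q_{k-1}}^{q_k}w$. These terms sum to at most $W(|m|^2)$. Since $w(0)=0$, it follows that

$$2\delta(m)\ge\sum_{k\ge-1}\int_{q_k}^{q_{k+1}}[w(y)-w(q_k)]\,dy+\sum_{k\ge0}\frac{|z_k|^2}{w_k}.$$

Now use $w_k\le\sqrt n$, and $w(y)-w(y')\ge c(y-y')^n$ for $0\le y'\le y\le1$. ∎

A state of small deficit is thus made of many thin layers, as in the incremental algorithms of [14,17]. It is nearly orthogonal to every shallow vector.

### 3.3 Comparing two such states

The next lemma shows that losses of overlap compose multiplicatively. Adding Euclidean distances would be too crude for part (iii).

**Lemma 3.** *Let $m,m'$ be time averages of $x$. Suppose their deficits are at most $\delta\le1$, their squared norms are within $\delta$ of $q$, and $Q=\langle m,m'\rangle\ge q/2$. Then for every $j$,*

$$|P_jm|\ge\frac Qq\,|P_jm'|-K\delta^{1/(2pn)} .$$

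*Proof.* We may assume that $\delta$ is small. The overlaps $Q_k=\langle P_km,P_km'\rangle$ are nondecreasing, because the kernels $C_k$ are. By Lemma 2 their increments are at most $K\delta^{1/p}$.

Take the scalar product of $w_k\Delta_{k+1}m=\Delta_{k+1}\Phi(m)+z_k$ with its primed counterpart, and sum over $k$. Cauchy–Schwarz and Lemma 2 give

$$\sum_{k\ge0}w_kw_k'(Q_{k+1}-Q_k)\le Q^n+K\sqrt\delta\le\sum_{k\ge0}nQ_k^{n-1}(Q_{k+1}-Q_k)+K\delta^{1/p}.$$

The second step compares $Q^n$ with a Riemann sum.

Let $D_k=\sqrt{q_kq_k'}-Q_k$. This sequence is nonnegative and nondecreasing, by Cauchy–Schwarz. Also $w_kw_k'-nQ_k^{n-1}\ge nD_k^{n-1}$. Therefore

$$D_k^{n-1}(Q-Q_k)\le K\delta^{1/p}\qquad\text{for every }k .$$

Put $\delta'=\delta^{1/(pn)}$. Let $\ell$ be the last index with $D_\ell\le\delta'$, or a sufficiently large index if there is no last one. Applying the last display at $\ell+1$, and using the bound on increments, gives $Q_\ell\ge Q-K\delta'$.

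Set $\lambda=|P_\ell m|/|P_\ell m'|$. Then

$$K\ge\lambda\ge\frac{Q_\ell}{|m'|^2}\ge\frac Qq-K\delta',\qquad|P_\ell m-\lambda P_\ell m'|^2=2\lambda D_\ell\le K\delta' .$$

For $j\le\ell$, apply $P_j$ to the vector in the second relation. For $j>\ell$, use $|P_jm|\ge|P_\ell m|\ge Q_\ell\,|P_jm'|/|m'|^2$. ∎

## 4. The plateau in a quiet window

The aim of this section is the following statement.

**Proposition 4.** *There are exponents $0<\gamma\le\gamma_0<1$ with the following property. Let $I=[t_0,t_0+L]$ be quiet, with $L$ large. Put $\tau_0=L^{\gamma_0}$, and let $m$ be the average of $x$ over $J=[t_0,t_0+\tau_0]$. Then*

$$\sup_I|E-E_{\rm th}|+\big|\,|m|^2-q\,\big|+\delta(m)\le KL^{-\gamma}.$$

*Moreover, for $s,t\in I$ with $0\le t-s\le\tau_0$,*

$$-KL^{-\gamma}\le C(t,s)-q\le KL^{-\gamma}+(1+t-s)^{-\gamma}.$$

Throughout the section $I$ is quiet and $\mu_0=\mu(t_0)$.

### 4.1 A comparison principle

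Define

$$f(y)=1-(1-y)_+^n,\qquad g(y)=\frac Ty+\beta f(y),\qquad U(y)=y\,[g(y)-\mu_0].$$

Integrate (2) over its second time argument. By (6) we may replace $C$ by $(1-b)_+$ and $\mu(t)$ by $\mu_0$. Since $0\le b\le1+1/L$ on $I$, this gives

$$\Big|\,\partial_tb(t,s)-T+\mu_0b(t,s)-\beta\int_s^tb(u,s)\,\big[-\partial_uf(b(t,u))\big]\,du\,\Big|\le\frac{K_0}L . \tag{13}$$

The factor in square brackets is nonnegative because $R\ge0$. This sign lets us compare $b$ with functions of the lag alone, without assuming that $b$ is stationary.

**Lemma 5.** *Given $c_0>0$, the following holds for every sufficiently small $\theta\in(0,1/2]$. Let $a\ge0$ be 1-Lipschitz on $[0,Y]$, with $a(0)\ge c_0$ and $U-K_0/L\ge c_0a^2$ on $[0,Y]$. Solve*

$$y'(\tau)=\frac{\theta\,a(y(\tau))}{1+\tau},\qquad y(0)=0 .$$

*Then $b(t,s)\ge y(t-s)$ for $s\le t$ in $I$, as long as $y$ stays in $[0,Y]$.*

*Proof.* Write $A(\tau)=a(y(\tau))$. From $|A'|\le\theta A/(1+\tau)$ we get $A>0$, and

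$$A(u)\le A(\tau)\sqrt{\frac{1+\tau}{1+u}}\qquad(u\le\tau).$$

Taking $u=0$ shows that $y'(\tau)\le\theta A(\tau)^2/c_0$. Since $f$ is $n$-Lipschitz,

$$y(\tau)f(y(\tau))-\int_0^\tau f(y(\tau-u))\,y'(u)\,du\le n\iint_{u,v\le\tau<u+v}y'(u)\,y'(v)\,du\,dv\le12\,n\theta^2A(\tau)^2 .$$

For the last step, use $y'(u)\le\theta A(\tau)(1+\tau)^{1/2}(1+u)^{-3/2}$. By symmetry take $v\ge u$. Then $v\ge\tau/2$, and $v$ ranges over an interval of length at most $u$.

If $\theta/c_0+12n\beta\theta^2<c_0$, we conclude that

$$y'(\tau)<T-\mu_0y(\tau)+\beta\int_0^\tau f(y(\tau-u))\,y'(u)\,du-\frac{K_0}L . \tag{14}$$

In particular $y'(0)<T$. By (5), $b>y$ at small positive lags.

Suppose equality first occurs at lag $\tau=t-s>0$. Then $\partial_tb(t,s)\le y'(\tau)$. At smaller lags $b\ge y$, so the integral in (13) is at least

$$\int_s^ty(u-s)\big[-\partial_uf(b(t,u))\big]du=\int_s^tf(b(t,u))\,y'(u-s)\,du\ge\int_0^\tau f(y(\tau-u))\,y'(u)\,du .$$

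Together, (13) and (14) give $\partial_tb(t,s)>y'(\tau)$, a contradiction. ∎

### 4.2 Locating the plateau

• *The shape of $g$.* On $(0,1]$,

$$g'(y)=\beta y^{-2}[\Lambda(y)-T^2],\qquad\Lambda(y)=ny^2(1-y)^{n-1}.$$

The function $\Lambda$ increases up to $y=2/p$ and then decreases. It equals $T_c^2$ at $y=1/n<2/p$. Hence $y_c:=1-q\le1/n$, and

$$T^2-\Lambda(y)\ge c\,(y_c-y)\qquad(0\le y\le y_c). \tag{15}$$

So $g$ decreases to a nondegenerate local minimum at $y_c$, increases, and then decreases again up to $y=1$. Its value at $y_c$ is $\mu_c:=g(y_c)=T-pE_{\rm th}$. Since $g(1/n)-g(1)=(n-1)\beta(T^2-T_c^2)\le0$, we have $\mu_c\le g(1)$.

Let $d(y)$ be the distance from $y$ to $\{y_c,1\}$. It follows that $y[g(y)-\mu_c]\ge c\,d(y)^2$ on $[0,1]$. For $y\ge1$ we have $y[g(y)-\mu_c]\ge-T(y-1)$.

We now apply Lemma 5 twice, with one value of $\theta$ small enough for both uses.

• *The multiplier cannot be much smaller than $\mu_c$.* Suppose $\kappa=\mu_c-\mu_0\ge K_1/L$, with $K_1$ a large constant. Take $Y=1+\kappa/2T$, which exceeds $1+1/L$.

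On $[0,Y]$ we have $U=y[g-\mu_c]+\kappa y\ge c(d^2+\kappa)$. So Lemma 5 applies with $a=d+\sqrt\kappa$. The barrier reaches $Y$ at a lag $\tau$ satisfying

$$\theta\log(1+\tau)=\int_0^Y\frac{dy}{a(y)}\le2\log\frac1\kappa+K .$$

Since $b\le1+1/L$ on $I$, this lag must exceed $L$. In all cases, therefore,

$$\mu_1:=\mu_0+\kappa_0\ge\mu_c,\qquad\kappa_0:=K_2L^{-\theta/2},$$

for a suitable constant $K_2$.

• *The response rises to a plateau.* Let $y_*\in(0,y_c]$ solve $g(y_*)=\mu_1$, and put $q_*=1-y_*$. Then $y_*\ge T/\mu_1\ge c$.

By (15), $y[g(y)-\mu_1]\ge c(y_*-y)^2$ on $[0,y_*]$. Also $U=y[g-\mu_1]+\kappa_0y$. For large $L$, Lemma 5 thus applies with $a=y_*-y$ and gives

$$b(t,s)\ge y_*\left[1-(1+t-s)^{-\theta}\right].$$

• *It stays there.* Put $\tau_0=L^{\theta/6}$ and $Z(\tau)=y_*+3\kappa_0\tau$. We claim that $b<Z$ at all lags up to $\tau_0$.

At a first contact $\partial_tb\ge3\kappa_0$, and the integral in (13) is at most $Zf(Z)$. The polynomial $y[g(y)-\mu_1]$ vanishes at $y_*$ with nonpositive slope. Hence, for large $L$,

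$$\partial_tb\le U(Z)+\frac{K_0}L\le\kappa_0Z+K(3\kappa_0\tau_0)^2+\frac{K_0}L\le2\kappa_0 .$$

This contradiction proves the claim.

Combining the two bounds with (6), for lags up to $\tau_0$ in $I$ we obtain

$$-KL^{-\theta/3}\le C(t,s)-q_*\le KL^{-\theta/3}+(1+t-s)^{-\theta}. \tag{16}$$

### 4.3 The plateau is marginal

We now show that $m$ is nearly a critical point in the radial direction. It plays the role of the dynamical TAP magnetization of [18].

A bar denotes the average over $u\in J$, and over $v\in J$ when $v$ is present. Put

$$\varepsilon=\tau_0^{-\theta}=L^{-\theta^2/6},\qquad\bar C(s)=\langle m,x(s)\rangle .$$

By (16), $\overline{|C(u,v)-q_*|}=O(\varepsilon)$. Likewise $|m|^2=q_*+O(\varepsilon)$, and $\bar C(s)=q_*+O(\varepsilon)$ for $s\in J$. Hence

$$\big|\overline{\Phi(x(u))}-\Phi(m)\big|^2=\overline{C(u,v)^n}-2\,\overline{\bar C(u)^n}+|m|^{2n}=O(\varepsilon).$$

Average (3) over both of its times in $J$. The time derivative and the term $2TR$ contribute $O(1/\tau_0)$. By (10), the second integral averages to $\langle m,\overline{\Phi(x(u))}\rangle$. Thus

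$$\mu_1q_*=nM+\mathcal E(m)+O(\sqrt\varepsilon),\qquad M=\overline{\int_0^uR(u,s)\,C(u,s)^{n-1}\,\bar C(s)\,ds}. \tag{17}$$

The quantity $M$ depends on the entire past, about which we know nothing. Convexity removes it. For $a,a'\ge0$,

$$\psi(a,a'):=a'^{\,n}+(n-1)a^n-na^{n-1}a'\ge0 .$$

By (4) and (10),

$$\mathcal E(m)-(n-1)\overline{E(u)}-nM=\overline{\int_0^uR(u,s)\,\psi\big(C(u,s),\bar C(s)\big)\,ds}.$$

The integrand is nonnegative, so we may discard all $s<t_0$. On the remaining range, replace $\bar C(s)$ by $q_*$ and $C$ by $1-b$, at a cost $O(\varepsilon)$. Substituting $a=1-b(u,s)$ and using (16) gives

$$\mathcal E(m)+(n-1)\frac{\mu_1-T}p-nM\ge\beta\int_{q_*}^1\psi(a,q_*)\,da-K\varepsilon . \tag{18}$$

The integral on the right equals $q_*^n-q_*+\frac{n-1}p(1-q_*^p)$. Eliminate $M$ between (17) and (18), and insert $\mu_1=T/y_*+\beta(1-q_*^n)$. The result is

$$\mathcal E(m)\ge\frac{q_*}p\left[\frac T{y_*}+\beta n\,y_*q_*^{n-1}\right]-K\sqrt\varepsilon=W(q_*)+\frac{\beta q_*}{p\,y_*}\left(T-\sqrt{\Lambda(y_*)}\right)^2-K\sqrt\varepsilon .$$

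Since $W(|m|^2)=W(q_*)+O(\varepsilon)$, this and (15) give

$$\delta(m)+c\,(y_c-y_*)^2\le K\sqrt\varepsilon .$$

By Lemma 2 both terms on the left are nonnegative, so each is $O(\sqrt\varepsilon)$. Therefore $q_*-q$ and $\mu_1-\mu_c$ are $O(\varepsilon^{1/4})$. Together with (4), (6) and (16), this proves Proposition 4 with $\gamma_0=\theta/6$ and $\gamma=\theta^2/24$. ∎

## 5. From quiet windows to aging

We now prove the theorem, enlarging $K$ and $r$ when needed.

• *Threshold and plateau, part (i).* Take $L=(K/\eta)^{1/\gamma}$ with $K$ large. If $[t,t+L]$ is quiet, Proposition 4 and (6) give all the stated bounds. The remaining times form a bounded set of measure $O(L^4)$.

• *Loss of memory, part (ii).* Let $m$ be the average associated with a quiet window of length $L$. By (11), (12) and Proposition 4,

$$\langle m,x(s)\rangle\le K\sqrt{k+1}\;L^{-\gamma/(2p)}+2^{-k}\qquad\text{for }k\ge9\sqrt n\,s . \tag{19}$$

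Choose $k=\lceil9\sqrt n\,s+\log_2(4/\eta)\rceil$ and $L=[K(1+s)/\eta]^A$, with $K$ and $A$ large constants. The right side of (19) is then at most $\eta/2$.

Suppose that $t\ge s+1$, that $[t,t+L]$ is quiet, and that

$$\int_t^{t+L}\big(\partial_uC(u,s)\big)^2du\le\frac{\eta^2}{4L}.$$

Then $C(\cdot,s)$ varies by at most $\eta/2$ on the window. Its average over $J$ is $\langle m,x(s)\rangle\le\eta/2$, so $C(t,s)\le\eta$. By (7), the displayed condition fails only on a bounded set of measure $O(L^2/\eta^2)$. This proves the bound on $C$.

For the response, (5) and (9) give, for integers $1\le j\le t$,

$$C(t,j)\ge2T\int_{j-1}^jR(t,u)R(j,u)\,du\ge c\int_{j-1}^jR(t,u)\,du .$$

Sum over $j\le\lceil s\rceil$, and apply the bound on $C$ to each term with $\eta$ replaced by $c\eta/(1+s)$.

• *No superaging, part (iii).* For every large $i$, the interval $[2^i,2^{i+1}]$ contains a quiet window of length $c\,2^{i/4}$, provided $c$ is small. Let $m_i$ be the associated average. Its deficit and $\big||m_i|^2-q\big|$ are at most $K2^{-\gamma i/4}$.

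Put $\gamma_1=\gamma/(8pn)$ and fix an integer $A\ge12p/\gamma$. Choose $\epsilon\in(0,1/2)$ so that $(1-\epsilon)^A>2^{-\gamma_1}$. Suppose that, for some large $i_0$,

$$\langle m_{i+1},m_i\rangle\ge(1-\epsilon)q\qquad\text{for all }i_0\le i<Ai_0 .$$

Take $j=\lceil9\sqrt n\,2^{i_0+1}\rceil$. By (11), $|P_jm_{i_0}|\ge\sqrt q/2$. Iterating Lemma 3, whose errors form a geometric series, gives

$$|P_jm_{Ai_0}|\ge\frac{\sqrt q}2\,(1-\epsilon)^{Ai_0}-K\,2^{-\gamma_1i_0}.$$

On the other hand, (12) gives

$$|P_jm_{Ai_0}|^2\le K\,2^{i_0}\,2^{-\gamma Ai_0/(4p)}\le K\,2^{-2i_0}.$$

These two bounds are incompatible for large $i_0$. Hence some $i\in[i_0,Ai_0)$ has $\langle m_{i+1},m_i\rangle<(1-\epsilon)q$.

This scalar product is an average of $C(t,t_w)$ over times $t_w\in[2^i,2^{i+1}]$ and $t\in[2^{i+1},2^{i+2}]$. At least one such pair therefore has $C(t,t_w)<(1-\epsilon)q$. Taking $i_0=\lceil\log_2s\rceil$ proves (iii).

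• *No fast relaxation, part (iv).* Put $t_0=t+1$ and $L=t^A$, with $A$ a large constant. Suppose $[t_0,t_0+L]$ were quiet. Proposition 4 would give $\langle m,x(t_0)\rangle\to q$ as $t\to\infty$. But (19), with $s=t_0$, would give $\langle m,x(t_0)\rangle\to0$.

So for large $t$ this window has $\nu$-mass greater than $t^{-3A}$, for every limit point $\nu$. It lies inside the open interval $(t,t^r)$ when $r\ge3A$. This proves (iv). ∎

## 6. Conclusion. What is left of the selection problem?

At every positive temperature up to $T_c$, the pure spherical $p$-spin glass ages on power-law time scales. It approaches the threshold and forgets its past in polynomial time, and its free energy relaxes no faster than a power law. Its effective age cannot outgrow its true age. None of these statements assumes a scaling form, weak memory, or monotonicity of the correlation function.

Three limitations should be kept in mind.

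– **The rates are not sharp.** We have not optimized $r$. The polynomial bounds control the total length of the exceptional times, but not their location.

– **Subaging is not excluded, and the scaling form (1) is not proved.** Deciding between $\mathcal T_w\sim t_w$ and the subaging proposed in [10,11] seems to require a sharp lower bound on the energy released each time the system decorrelates. The entropy bound of Section 2 is too weak for that.

– **Purity is essential.** It ties $\mu$ to the energy in (4), and this is what makes the deficit small. Mixed models, whose aging is expected to be richer [19], are not covered.

## References

[1] J.-P. Bouchaud, L. F. Cugliandolo, J. Kurchan and M. Mézard, *Out of equilibrium dynamics in spin-glasses and other glassy systems*, cond-mat/9702070.

[2] L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. **71**, 173 (1993).

[3] A. Crisanti, H. Horner and H.-J. Sommers, Z. Phys. B **92**, 257 (1993).

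[4] G. Ben Arous, A. Dembo and A. Guionnet, *Cugliandolo–Kurchan equations for dynamics of spin-glasses*, math/0409273.

[5] A. Dembo, A. Guionnet and C. Mazza, *Limiting dynamics for spherical models of spin glasses at high temperature*, math/0609546.

[6] A. Dembo and E. Subag, *Dynamics for spherical spin glasses: Gibbs distributed initial conditions*, arXiv:2503.23342.

[7] M. Sellke, *The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses*, arXiv:2305.07956.

[8] G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields **120**, 1 (2001).

[9] G. Ben Arous, R. Gheissari and A. Jagannath, *Bounding flows for spherical spin glass dynamics*, Commun. Math. Phys. **373** (2020).

[10] B. Kim and A. Latz, Europhys. Lett. **53**, 660 (2001).

[11] A. Andreanov and A. Lefèvre, *Crossover from stationary to aging regime in glassy dynamics*, cond-mat/0606574.

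[12] L. F. Cugliandolo, D. S. Dean and J. Kurchan, *Fluctuation-dissipation theorems and entropy production in relaxational systems*, cond-mat/9705002.

[13] W. Götze and L. Sjögren, J. Math. Anal. Appl. **195**, 230 (1995).

[14] E. Subag, *Following the ground states of full-RSB spherical spin glasses*, Commun. Pure Appl. Math. **74** (2021).

[15] B. Huang and M. Sellke, *Tight Lipschitz hardness for optimizing mean field spin glasses*, arXiv:2110.07847.

[16] C. Jones and L. Pesenti, *Fourier analysis of iterative algorithms*, arXiv:2404.07881.

[17] A. El Alaoui, A. Montanari and M. Sellke, *Optimization of mean-field spin glasses*, arXiv:2001.00904.

[18] G. Biroli, J. Phys. A **32**, 8365 (1999).

[19] J. Lang, V. Citro, L. Leuzzi and F. Ricci-Tersenghi, *Aging phase diagram and exact asymptotic energies of mixed spherical spin glasses*, arXiv:2608.20623.
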